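\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\mm{\overline{\mathcal{M}}}
\def\hh{\overline{\mathcal{H}}}
\def\fS{\mathfrak{S}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{On the Kodaira dimension of unordered Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\cH_{g,k}$ be the Hurwitz space of simply branched complex covers $f\colon C\to\PP^1$ of degree $k$ and genus $g$, taken up to automorphisms of the target. The $b=2g+2k-2$ branch points are \emph{not ordered}. This is an irreducible variety of dimension $b-3$. Its compactification by admissible covers \cite{HM}, \cite{ACV} carries a branch map and a source map
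$$\mm_{0,b}/\fS_b\ \xleftarrow{\ \mathfrak b\ }\ \hh_{g,k}\ \xrightarrow{\ \sigma\ }\ \mm_g .$$
When $k\le\frac{g+1}{2}$, the map $\sigma$ is birational onto the $k$-gonal locus $\mm^1_{g,k}$, see \cite{AC}. The birational type of $\hh_{g,k}$ thus decides whether a general curve of given genus and gonality can be written down using free parameters. Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $g_0$ such that $\hh_{g,k}$ is a variety of general type whenever $g\ge g_0$ and $7\le k\le g$.
\end{theorem}

The statement concerns a smooth projective model of $\hh_{g,k}$, and $g_0$ does not depend on $k$. Hence \emph{only finitely many Hurwitz spaces with $7\le k\le g$ fail to be of general type}. This establishes, in that range, Mumford's principle that moduli spaces are of general type with finitely many exceptions, whose validity for Hurwitz spaces was raised in \cite{F}.

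The bound $k\le g$ is sharp. The space $\hh_{g,g+1}$ is birational to a universal Picard variety and has Kodaira dimension $3g-3$ for $g\geq 12$, while $\hh_{g,k}$ is uniruled for $k\ge g+2$, see \cite{M}. At the other end, $\hh_{g,k}$ is unirational for $k\le5$. The only degree that we leave aside in large genus is therefore $k=6$. Together with these facts, Theorem \ref{main} gives:

\begin{theorem}\label{class}
(i) For $g\ge g_0$, every gonality locus $\mm^1_{g,k}$ with $k\ge7$ is of general type.

(ii) For $k\ge g_0$ and every $g$, the Kodaira dimension of $\hh_{g,k}$ equals $2g+2k-5$ if $g\ge k$, it equals $3g-3$ if $g=k-1$, and it equals $-\infty$ if $g\le k-2$.
\end{theorem}

To our knowledge, $\hh_{g,k}$ has so far been shown to be of general type only in cases where it dominates $\mm_g$. For sporadic unirationality results when $k\geq 6$ we refer to \cite{G}, \cite{ST}. Farkas \cite{F} proved positivity of the canonical class on partial compactifications of four Hurwitz spaces of small genus, and pointed to the extension of pluricanonical forms to a resolution as a major obstacle. Farkas and Mullane \cite{FM} showed that the canonical class of the stack of admissible covers with \emph{ordered} branch points is big for all $g\ge2$ and $k\ge3$. That stack is ramified over the unordered one, so their result does not descend.

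\vskip 4pt

In Section 1 we give a numerical criterion for general type which accounts for the singularities. In Section 2 we produce pseudo-effective classes to which it applies. When $g$ exceeds a constant multiple of $k^2$ one class suffices. It comes from the Bogomolov inequality for bundles attached to two representations of a subgroup $\fS_7\subseteq\fS_k$. Bogomolov expressions have been used on Hurwitz spaces in \cite{St} and \cite{DP}, and bundles attached to representations of $\fS_k$ are studied in \cite{CVZ}.

The remaining range $\sqrt g\lesssim k\le \frac{g+1}{2}$ contains most gonalities, and it needs three further constructions. The first is the Hodge index theorem, applied to a family of covers and to its Galois closure, in the spirit of Kulikov's work on generic coverings \cite{Ku}. The second is a slope bound close to $6$, obtained by differentiating the equation of the Harris--Mumford divisor along the $k$-gonal locus, which that divisor contains. These two fall short of the canonical class by a term of order $1/k$. The third construction makes up the difference by producing sections that vanish to high order on nodal covers. For this we adapt the idea of Bakker and Grushevsky \cite{BG}, who bound the slope of $\mm_g$ by counting sections in a larger genus and restricting them repeatedly to the boundary. Hurwitz numbers take the place of their Weil--Petersson volumes. The classes are combined in Section 3. We make no attempt to compute $g_0$.

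\section{Divisors and pluricanonical forms on Hurwitz spaces}

Throughout, $k\ge7$. Let $\overline H_{g,k}$ be the quotient by $\fS_b$ of the stack of twisted stable maps of \cite{ACV}. It is smooth and proper, has trivial generic stabilizer, and its boundary has normal crossings. Its coarse space is $\hh_{g,k}$. Divisor classes have real coefficients.

\subsection{Boundary classes} The general point of an irreducible boundary divisor $E$ is a cover $f\colon C\to R_1\cup R_2$ with $i\le b/2$ branch points on $R_1$. We index the nodes of $C$ by $j$ and write $m_j$ for their ramification indices, so that $\sum m_j=k$. A component $A$ of $C$ has degree $d_A$ and contains $i_A$ of the $b$ simple ramification points. We set
$$\ell_E:=\mathrm{lcm}(m_j)\,[E].$$
In a one-parameter family, a node of the target with local equation $zz'=t^l$ is said to have \emph{length} $l$. The degree of $\ell_E$ on the family is the total length of the nodes of type $E$. For a class given as a combination of the $\ell_E$, we denote the coefficient of $\ell_E$ by a subscript $E$.

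If $i=2$, we say that $E$ is of type $\Delta$, $T$ or $D$ according to whether the two monodromy transpositions on $R_1$ are equal, share one letter, or are disjoint. Type $\Delta_0$ means type $\Delta$ with $f^{-1}(R_2)$ connected. We write $\ell_\Delta,\ell_T,\ell_D,\ell_{\Delta_0}$ for the corresponding sums.

Let $\psi$ be the sum of the cotangent classes at the branch points. We pull back from $\mm_g$ the Hodge class $\lambda$ and the class $\delta^*:=\delta_0+5\sum_{a\ge1}\delta_a$. Then
\begin{equation}\label{taut}
\psi_E=\frac{i(b-i)}{b-1},\qquad
\lambda_E=\frac{\psi_E}8-\frac1{12}\sum_j\Bigl(m_j-\frac1{m_j}\Bigr),\qquad
\delta^*_E=\sum_j\frac{\varepsilon_j}{m_j}.
\end{equation}
Here $\varepsilon_j=1$ if the node $j$ is non-separating, $\varepsilon_j=0$ if it cuts off a subcurve of genus zero, and $\varepsilon_j=5$ otherwise. The formula for $\lambda$ is from \cite{KKZ}, \cite{GK}. The branch map of stacks is finite and log \'etale. Hence the log canonical class of $\overline H_{g,k}$ is the ample class $\psi-\sum_E\ell_E$, see \cite[Section 1]{FM}.

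\subsection{Extension of pluricanonical forms} The next criterion imposes no condition when $i=3$ or $4$. Its proof is a logarithmic form of the Reid--Tai argument of \cite{HM}.

\begin{proposition}\label{criterion}
Assume $b\ge20$. Let $\mathfrak D=\sum\mathfrak D_E\ell_E$ be pseudo-effective, and put $\gamma_E:=\psi_E-1-\mathfrak D_E$. Suppose that
$$\gamma_E>2\ \text{ in type }\Delta,\qquad \gamma_E>\tfrac23\ \text{ in type }T,\qquad \gamma_E>1\ \text{ in type $D$ and whenever } i\ge5 .$$
Then $\hh_{g,k}$ is of general type.
\end{proposition}

\begin{proof}
Moving $\mathfrak D$ slightly towards the log canonical class, we may assume that it is big and rational. For $n$ sufficiently divisible, a nonzero section of $n\mathfrak D$ is an $n$-canonical form $\eta$ which is regular on the open Hurwitz stack. It suffices to show that $\eta$ is regular on a smooth projective model. From now on $\gamma_E$ denotes the order of $\eta$ along $E$ as a logarithmic form, divided by $n\cdot\mathrm{lcm}(m_j)$. The assumed inequalities continue to hold.

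\vskip 3pt
\noindent\emph{Step 1: the cases $i=3,4$.} Near a general point of $E$ use the branch points as coordinates, fixing three of those on $R_2$. Let $z_1,\dots,z_i$ be the colliding ones, and write $\eta=F\cdot(dz_1\wedge\cdots\wedge dz_{b-3})^n$. Let $\Phi$ be the product of the $N$ determinations of $F$ obtained by braiding $z_1,\dots,z_i$. In the braid orbit of the $i$-tuple of transpositions, let $p_\Delta$ and $p_T$ be the proportions of tuples whose first two entries are of type $\Delta$ and $T$.

A determination of $F$ which degenerates along $z_1=z_2$ into the divisor $E'$ has order $n(\gamma_{E'}-1)$ there. So $\Phi$ has order at least $nN(p_\Delta-p_T/3)$ along each diagonal, and it is holomorphic elsewhere. Its order along $z_1=\dots=z_i$ is $nN(\gamma_E-i+1)$. Therefore
$$\gamma_E\ge i-1+\binom i2\Bigl(p_\Delta-\frac{p_T}3\Bigr)\ge1 .$$
Suppose $i=3$ and that the transpositions, viewed as edges, do not form a forest. Then either they commute, and $p_T=0$, or they generate $\fS_3$. In the second case the orbit consists of the eight generating triples with a given product, so $p_\Delta=\frac14$ and $p_T=\frac34$. In both cases $\gamma_E\ge2$.

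\vskip 3pt
\noindent\emph{Step 2: ages.} Consider a general point of a prime divisor $\{t=0\}$ on the smooth model. After extracting a root of $t$, the family of covers has an admissible limit $C\to(R,p_1,\dots,p_b)$. The nodes $e$ of $R$ have rational lengths $l_e$ with respect to $t$. A generator $\phi$ of the Galois group acts on this limit, and so on the logarithmic cotangent space $\Omega=H^0\bigl(R,\omega_R^2(\sum p_a)\bigr)$. If its eigenvalues are $\exp(2\pi\sqrt{-1}\,a_\nu)$ with $0\le a_\nu<1$, put $\age(\phi)=\sum a_\nu$. For the appropriate generator, a logarithmic eigenform pulls back to $t^{a_\nu}$ times a logarithmic form. Hence
$$\mathrm{ord}_t(\eta)\ge n\Bigl(\sum_e\gamma_el_e+\age(\phi)-1\Bigr),$$
and we may assume that
\begin{equation}\label{junior}
\sum_e\gamma_el_e+\age(\phi)<1 .
\end{equation}

As a representation, $\Omega$ is the sum of the permutation representation on the nodes and of the spaces of quadratic differentials with simple poles on the components of $R$. Some component is invariant, since otherwise $\phi$ exchanges two subspaces of dimension $\frac b2-2$. An orbit of $r$ nodes contributes $\frac{r-1}2$ to the age. So at most one pair of nodes is exchanged, and then each of the two cuts off a single component with two marked points.

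Suppose $\phi$ rotates a component with order $N\ge2$. Let there be $a$ free orbits of special points, and let $\nu$ of the two fixed points be special. The quadratic differentials have a basis $z^r(dz/z)^2/P(z^N)$ with $1\le r\le aN-1$, where an extreme value of $r$ is omitted for each non-special fixed point. If $\nu=0$, then (\ref{junior}) gives $aN\le6$ and $b\le8$, which is excluded. The other possibilities, with lower bounds for their ages, are
$$\begin{array}{c|ccccc}
(N,a,\nu)&(2,1,1)&(3,1,1)&(2,2,1)&(2,1,2)&(4,1,1)\\ \hline
\age&0&1/3&1/2&1/2&3/4 .
\end{array}$$
Call a rotated component \emph{large} if it is of one of the last three kinds or carries the exchanged nodes. It accounts for an age of at least $1-\frac1N\ge\frac12$, so there is at most one. All other rotated components are leaves of $R$ with two or three marked points. Since $b\ge20$, a large component must meet a pointwise fixed component in a node with $i\ge3$. This node has $l_e\in\frac1N\mathbb Z$ and $\gamma_e\ge1$, contradicting (\ref{junior}). So no component is large.

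A node between two pointwise fixed components has integral length, hence is of type $T$ by (\ref{junior}). It follows that $R$ consists of a pointwise fixed component $R_*$ and of leaves. Each leaf either has two marked points and $l_e\in\frac12\mathbb Z$, or has three cyclically permuted marked points and $l_e\in\frac13\mathbb Z$.

\vskip 3pt
\noindent\emph{Step 3: the leaves.} By (\ref{junior}) and Step 1, no leaf is of type $\Delta$, and a leaf with three points has $l_e=\frac13$ and transpositions forming a forest. Leaves of type $T$, of type $D$ and with three points contribute at least $\frac13$, $\frac12$ and $\frac23$ to (\ref{junior}). So there are at most two leaves, and if there are two, one is of type $T$. Each component of $C$ over a leaf contains a single node, so the preimage $C_*$ of $R_*$ is connected. On it $\phi$ induces a deck transformation $\iota$.

Suppose $\iota\ne1$. It fixes each simple ramification point of $C_*$, so it is an involution. The cover $C_*/\iota\to R_*$ has degree $k/2\ge4$ and is branched only at the nodes. It is therefore totally ramified over two nodes, which is impossible when one of them is of type $T$.

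So $\iota=1$. The braid described by the points of a leaf as $t$ circles the origin then fixes their tuple of transpositions. In type $T$ this forces $2l_e\in3\mathbb Z$, and in type $D$ it forces $l_e\in\mathbb Z$. Both contradict (\ref{junior}). For three points and $l_e=\frac13$ it forces the three transpositions to be equal, which is not the case. Hence $R$ is smooth and $\phi$ is trivial. A neighbourhood of our point then maps to the open Hurwitz stack, where $\eta$ is regular.
\end{proof}

\section{Pseudo-effective divisors on Hurwitz spaces}

A \emph{test family} is a family of admissible covers $f\colon\cC\to\cP$ over a smooth complete curve $B$ which passes through a very general point of $\hh_{g,k}$. By \cite{BDPP}, a class of non-negative degree on all test families is pseudo-effective. We use the same letter for a class and for its degree on $B$.

Put $G=\fS_k$. After a finite base change we also have the family $\pi\colon\cX\to\cP$ of admissible $G$-Galois closures, and all ramification points are given by sections. For a transposition $\tau$, let $R_\tau\subseteq\cX$ be the union of the ramification sections fixed by $\tau$. These divisors are disjoint, and
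\begin{equation}\label{Rtau}
R_\tau^2=-\frac{|G|}{4}\binom k2^{-1}\psi .
\end{equation}

\subsection{Divisors from the Hodge index theorem} Set $x:=b/k$. Consider the Euclidean space with orthonormal basis $e_\tau$ indexed by the transpositions. Let $\Pi$ be the projection onto the orthogonal complement of the $k$ vectors $s_a=\sum_{a'\neq a}e_{(a\,a')}$. For $w=\sum w_\tau e_\tau$ one has
$$\|\Pi w\|^2=\sum_\tau w_\tau^2-\frac1{k-2}\sum_a\langle w,s_a\rangle^2+\frac{2}{(k-1)(k-2)}\Bigl(\sum_\tau w_\tau\Bigr)^2 .$$
Given $E$ and one of the two sides $R_1,R_2$, the components $A$ over that side partition the sheets. Let $w=\sum_Ai_A\bar e_A$, where $\bar e_A$ is the average of the $e_\tau$ over the transpositions of the sheets of $A$. Define $c_E$ as the larger of the two resulting values of $\|\Pi w\|^2$. If a side has only one component $A$ of degree greater than one, then
\begin{equation}\label{cE}
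c_E\ge\frac{2i_A^2}{d_A(d_A-1)}\cdot\frac{(k-d_A)(k-d_A-1)}{(k-1)(k-2)} .
\end{equation}
In type $D$ we have $c_E\ge 2\frac{k-3}{k-1}+\frac4{(k-1)(k-2)}$.

\begin{proposition}\label{hodge}
(i) The class $\mathfrak W$ with $\mathfrak W_E=\frac{k-3}{k-1}\psi_E-c_E$ is pseudo-effective.

(ii) For each $E$ there are real numbers $u_j$ satisfying
\begin{equation}\label{kirch}
\sum_{j\in A}u_j=i_A\ \text{ for $A$ over }R_1,\qquad \sum_{j\in A}(m_jx-u_j)=i_A\ \text{ for $A$ over }R_2,
\end{equation}
such that the class $\mathfrak X$ with the following coefficients is pseudo-effective:
$$\mathfrak X_E=\sum_j\frac{u_j(m_jx-u_j)}{m_j}-\Bigl(x-\frac12\Bigr)\psi_E .$$
\end{proposition}

\begin{proof}
Let $S$ be a divisor of fibre degree zero on $\cC$ or $\cX$. A node $e$ divides its fibre of $\cP$ into two sides. Let $\Phi_e=\sum\Phi_AA$ be a real combination of the connected components $A$ of the preimages of these sides. Then $\Phi_e^2=-\sum_j\frac{m_j}{l_e}(d\Phi)_j^2$, where $(d\Phi)_j$ is the jump of the coefficient across the node $j$ over $e$. The $\Phi_e$ for distinct $e$ are orthogonal. The Hodge index theorem gives $(S+\sum\Phi_e)^2\le0$, that is,
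\begin{equation}\label{index}
-S^2\ge\sum_e\bigl(2S\cdot\Phi_e+\Phi_e^2\bigr).
\end{equation}

(i) Apply (\ref{index}) on $\cX$ to each coordinate of $S=\sum_\tau(\Pi e_\tau)R_\tau$, and add. By (\ref{Rtau}) the left side becomes $\frac{|G|}4\frac{k-3}{k-1}\psi$. For each $e$ take the side defining $c_E$, with monodromy group $G_e=\prod\fS_{d_A}$. Its preimage has $|G|/|G_e|$ connected components. On each of them the degree of $S$ is a $G$-translate of $\frac{|G_e|}2\Pi w$, and the indices $m_j$ add up to $|G_e|$. Take $\Phi_A=l_e\deg(S|_A)/|G_e|$ on this side and zero on the other. The contribution of $e$ is then $\frac{|G|}4l_ec_E$.

(ii) On $\cC$ take $S=\mathrm{Ram}(f)-\frac1kf^*\mathrm{Br}(f)$, where only the horizontal parts of the ramification and branch divisors are meant. Then $-S^2=(\frac12-\frac1k)\psi$. Maximize the contribution of $e$ in (\ref{index}). The maximum is $l_e\sum\varphi_j^2/m_j$, where $\varphi_j=m_j(d\Phi)_j/l_e$ is a flow from the first side to the second with sources $\deg(S|_A)$. This flow depends only on $E$. Put $u_j=\varphi_j+m_ji/k$. The flow equations become (\ref{kirch}), and since $\sum u_j=i$,
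$$\sum_j\frac{\varphi_j^2}{m_j}=\frac{b-1}k\psi_E-\sum_j\frac{u_j(m_jx-u_j)}{m_j}.\qedhere$$
\end{proof}

\subsection{A divisor from the Bogomolov inequality}

\begin{proposition}\label{bog}
There is an absolute constant $C$ such that for $b\ge k^2$ the following class is pseudo-effective:
$$\mathfrak B=\Bigl(1+\frac Cb\Bigr)\psi-4\ell_\Delta-\Bigl(2+\frac1{3(k-2)(k-3)}\Bigr)\ell_D-\Bigl(\frac43+\frac{16}{81(k-2)}\Bigr)\ell_T .$$
\end{proposition}

Fix the standard subgroup $\fS_7\subseteq G$. Let $V$ be its irreducible representation for the partition $(4,3)$ or $(5,2)$. Both have dimension $14$, and their characters on the cycle types $(2),(3),(2,2)$ are $4,-1,2$ and $6,2,2$. Put $P_\tau=\frac12(1-\tau)\in\mathrm{End}(V)$ for each of the $21$ transpositions of $\fS_7$, and $P_\tau=0$ for the other transpositions of $G$. On $\cX$ we consider the vector bundle
$$\cE':=\{s\in V\otimes\OO_{\cX}:\ P_\tau s\text{ vanishes along }R_\tau\text{ for all }\tau\}.$$
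The next proof uses the familiar fact that a logarithmic connection bounds the gaps in a Harder--Narasimhan filtration; compare \cite{LL}.

\begin{lemma}\label{spread}
If $b\ge k^2$, then $\mu_{\max}(\cE')-\mu(\cE')\le300\,|G|$ on the Galois closure of a general cover.
\end{lemma}

\begin{proof}
Choose a monodromy tuple in which every transposition $\tau$ of $G$ occurs $2N_\tau$ times in a row, with $N_\tau\in\{N,N+1\}$ and $N\ge1$. Let the branch points of each block come together. The Galois cover has local equations $y^2=\prod(z-z_a)$ and degenerates to a union of $|G|$ copies of $\PP^1$. The bundle extends over this family by the condition that $y$ divide $P_\tau s$. On each copy of $\PP^1$ it restricts to a bundle $\cE_0\subseteq V\otimes\OO$, defined by the vanishing of $P_\tau s$ to order $N$ or $N+1$ at $21$ distinct points, one for each $\tau\in\fS_7$.

Differentiation gives a connection $\cE_0\to\cE_0(19)$. Write $\cE_0=\bigoplus\OO(a_r)$ with $a_1\ge a_2\ge\cdots$. Let $\mathcal F$ be the sum of the terms before the first gap greater than $19$, or $\mathcal F=\cE_0$ if there is none. The connection preserves $\mathcal F$, so $\mathcal F=\cE_0\cap(V'\otimes\OO)$ for a subspace $V'\subseteq V$. By Schur's lemma $\sum P_\tau$ is a scalar $p\le21$. If $P'$ is the orthogonal projection onto $V'$, then
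$$\deg\mathcal F\le-N\sum_\tau\mathrm{rk}(P_\tau|_{V'})\le-N\sum_\tau\mathrm{tr}(P'P_\tau)=-Np\dim V' .$$
Since $\mu(\cE_0)\ge-(N+1)p$, we get $a_1\le\mu(\mathcal F)+13\cdot19\le\mu(\cE_0)+300$.

Now extend a subbundle on the geometric generic fibre to a saturated subsheaf on a resolution of the total space, after base change. Its degree is the sum, with multiplicities, of its degrees on the components of the special fibre. On exceptional curves $\cE'$ is trivial, so these contribute non-positively. This gives the bound for one cover, and semicontinuity gives it for a general one.
\end{proof}

\noindent\emph{Proof of Proposition \ref{bog}.}
For a bundle of rank $r$ on a surface put $\disc=(c_1/r)^2-2\mathrm{ch}_2/r$. With respect to the normalized trace on $V$, let $v_0,v_1,v_2$ be the covariances of two transpositions of $\fS_7$ which are equal, share one letter, or are disjoint. The character values give
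\begin{equation}\label{cov}
\Bigl(\frac{v_1}{v_0},\frac{v_2}{v_0}\Bigr)=\Bigl(-\frac16,\frac1{15}\Bigr)\ \text{ for }(4,3),\qquad \Bigl(-\frac1{20},-\frac1{20}\Bigr)\ \text{ for }(5,2).
\end{equation}
Set $\varpi=21/\binom k2$. By (\ref{Rtau}) we have $\disc(\cE')=\varpi v_0|G|\psi/16$.

Consider a leaf of a fibre of $\cP$ with two branch points and a node of length $l$. Let $Z\cong\PP^1$ be a component above it. Its stabilizer $G_Z$ has order $2,6,4$ in types $\Delta,T,D$, and $Z^2=-|G_Z|/l$. For each transposition $\tau\in G_Z$ we have $R_\tau\cdot Z=2$. We claim that near $Z$ the bundle $\cE'$ is a sum of line bundles of degrees $-d_1,\dots,-d_{14}$ on $Z$. The $d_r$ are the eigenvalues of $\sum_{\tau\in G_Z}2P_\tau$, with one exception: if $G_Z\cong\fS_3$ lies in $\fS_7$, each two-dimensional irreducible summand of $V|_{G_Z}$ gives $(2,4)$ instead of $(3,3)$.

The claim is clear on summands where the $P_\tau$ commute. In the exceptional case, a neighbourhood of $Z$ is the blow-up of $(y,y',t^{l/3})$ in the surface $yy'=t^{2l/3}$, with $\fS_3$ acting dihedrally on $(y,y')$. The equivariant sections $(y,y')$ and $(y'^2,y^2)$ vanish along $\frac l3Z$ and $\frac{2l}3Z$ and have determinant $y^3-y'^3$. They identify the summand with $\OO(\frac l3Z)\oplus\OO(\frac{2l}3Z)$, which proves the claim.

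For every such $Z$, twist the $r$th line bundle by the Cartier divisor $-d_rlZ/|G_Z|$. We obtain a bundle $\cE\subseteq\cE'$, and each $Z$ lowers the discriminant by $l\Var(d_r)/|G_Z|$, where $\Var$ is the variance. There are $|G|/|G_Z|$ curves $Z$ over the leaf, and their stabilizers are equidistributed in a conjugacy class. The mean of $\Var(d_r)$ over them equals
$$\varpi v_0,\qquad \varpi\Bigl(3v_0+\frac5{k-2}\bigl(6v_1+\tfrac23(v_0-v_1)\bigr)\Bigr),\qquad 2\varpi\Bigl(v_0+\frac{20v_2}{(k-2)(k-3)}\Bigr)$$
in types $\Delta,T,D$. Here $\frac23(v_0-v_1)$ is the fraction of $V$ made up by the two-dimensional summands. It follows that
\begin{multline}\label{disc}
\frac{16\disc(\cE)}{\varpi v_0|G|}=\psi-4\ell_\Delta-\Bigl(\frac43+\frac{40(1+8v_1/v_0)}{27(k-2)}\Bigr)\ell_T\\
-\Bigl(2+\frac{40\,v_2/v_0}{(k-2)(k-3)}\Bigr)\ell_D .
\end{multline}

For a nef divisor $H$ with $H^2>0$, the Bogomolov inequality in the form given in \cite{La} reads
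$$\disc(\cE)\ge-(\mu_{\max}-\mu)(\mu-\mu_{\min})/H^2,$$
with slopes taken with respect to $H$. We apply it on a resolution of $\cX$ with $H=H_0+\varpi\psi F$, where $F$ is a fibre and $H_0=\pi^*\omega_{\cP/B}(\mathrm{Br}(f))$ is nef. Then $H^2\ge2\varpi\psi|G|(b-2)$.

Subsheaves of $\cE\subseteq V\otimes\OO$ have non-positive $H_0$-slope. As $H_0\cdot R_\tau=0$ and $H_0\cdot Z=|G_Z|$, the $H_0$-slope of $\cE$ is at least $-\varpi|G|(\ell_\Delta+\ell_T+\ell_D)\ge-\varpi|G|\psi$. With Lemma \ref{spread} we get $\mu_{\max}-\mu\le301\varpi|G|\psi$, and $\mu-\mu_{\min}$ is at most $13$ times this. So (\ref{disc}) is at least $-C\psi/b$ with $C$ absolute. Averaging over the two choices of $V$ and using (\ref{cov}) gives $\mathfrak B\ge0$ on the test family. \hfill$\Box$

\subsection{Jets of the Harris--Mumford divisor}

\begin{proposition}\label{slope}
There is an absolute constant $C$ such that for $g\ge2k-1$ the class
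$\bigl(6+C(\frac1g+\frac g{k^3})\bigr)\lambda-\delta^*$
is pseudo-effective on $\hh_{g,k}$.
\end{proposition}

\begin{proof}
Let $g'\in\{g,g+1\}$ be odd. By \cite{HM}, the closure $\mathfrak H$ of the locus of curves of genus $g'$ with a pencil of degree $\frac{g'+1}2$ is a divisor of class
$$c\Bigl((g'+3)\lambda-\frac{g'+1}6\delta_0-\sum_{a\ge1}a(g'-a)\delta_a\Bigr),\qquad c>0 .$$
Let $Y\subseteq\mm_{g'}$ be the $k$-gonal locus if $g'=g$. If $g'=g+1$, let it be the closure of the locus of $k$-gonal curves of genus $g$ with an elliptic tail attached. We first show that the multiplicity $m$ of $\mathfrak H$, on the moduli stack, at a general point of $Y$ satisfies
\begin{equation}\label{mult}
m\le3c\,g'^3/k^3 .
\end{equation}

Form a chain of fixed elliptic curves $(E_a,p_a)$, for $1\le a\le g'$, by gluing a point $q_a\in E_a$ to $p_{a+1}$. Varying the $q_a$ defines a map from $\prod_{a=2}^{g'-1}E_a$ to the moduli stack. If no $q_a-p_a$ is torsion, the chain is Brill--Noether general \cite{W} and lies outside $\mathfrak H$. The pull-back of $\mathfrak H$ is thus a sum of pull-backs of effective divisors $D_a$ on the factors. As $q_a$ moves, the only negative boundary contributions are $-1$ from each of the two nodes on $E_a$. Hence $\deg D_a\le c\,g'^2/2$.

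An elliptic curve has at least $\frac35n^2$ points of exact order $n$, so at least $k^3/5$ points of order between $2$ and $k$. Choose $n\in[2,k]$ with probability proportional to the number of points of order $n$, and then choose each $q_a-p_a$ at random of order $n$. The expected value of $\sum_a\mathrm{mult}_{q_a}D_a$ is at most $\frac52c\,g'^3/k^3$. Each of these chains carries an admissible cover of degree $n$, totally ramified at the nodes. Since $\mm^1_{g,n}\subseteq\mm^1_{g,k}$, it lies in $Y$. Multiplicity can only grow under specialization and pull-back, so (\ref{mult}) follows.

Now take the stable model of a test family, with relative dualizing sheaf $\omega$, and put $\kappa=\omega^2\le12\lambda$. Since $\omega$ is nef, a line subbundle of the bundle of quadratic differentials has degree at most $\kappa/(g-1)$. The same holds after any finite base change. In characteristic zero this means that the bundle has $\mu_{\max}\le\kappa/(g-1)$.

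Suppose $g'=g$. The cotangent bundle $\Omega$ of the moduli stack, restricted to $B$, is a subsheaf of this bundle. The $m$-jet of the equation of $\mathfrak H$ is a nonzero section of $\OO(\mathfrak H)\otimes\mathrm{Sym}^m\Omega$ on $B$. Therefore
\begin{equation}\label{jet}
\mathfrak H\cdot B+\frac{m\kappa}{g-1}\ge0 .
\end{equation}
Since $a(g'-a)\ge\frac56(g'+1)$, the assertion follows from (\ref{mult}) and (\ref{jet}).

If $g'=g+1$, attach a fixed elliptic tail along a general multisection in a large multiple of the ample class $\omega+\epsilon F$, where $F$ is a fibre. Divide all degrees by the degree of the multisection and let $\epsilon\to0$. The cotangent line at the attaching point then has degree $\kappa/(2g-2)$. The quadratic differentials of the new family are an extension of the old ones, this line, and trivial bundles, so (\ref{jet}) still holds. The new node adds $cg\kappa/(2g-2)$ to $\mathfrak H\cdot B$, which only affects $C$.
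\end{proof}

\subsection{Sections vanishing along nodal covers} Let $h$ be the class with $h_E=\frac{i(i-1)}{b-1}$. Note that $h_E\le\psi_E$.

\begin{proposition}\label{nodal}
For every integer $t\ge1$ there is $k(t)$ such that for all $k\ge k(t)$ and $g\ge1$ the class $\mathfrak N_t:=h-\frac{tk}{34b}\,\ell_{\Delta_0}$ is effective.
\end{proposition}

\begin{proof}
Let $X_b$ be the normalization of $\PP^b=\mathrm{Sym}^b\PP^1$ in the space of simply branched degree $k$ covers of a \emph{fixed} line. It is irreducible and finite over $\PP^b$, of degree the Hurwitz number $n_b$. Let $L$ be the pull-back of $\OO(1)$. Set $J=\lceil b/t\rceil$ and $M=tk/b$.

\vskip 3pt
\noindent\emph{Step 1: Taylor coefficients.} Consider covers with branch form $F$ of degree $b$, together with unordered pairs $\{p_r,p_r'\}$ of distinct points over $w_r\in\mathbb C$, for $r=1,\dots,J$. These data form an irreducible variety, since the monodromy is $\fS_k$. Let $Z$ be the normalization of $\PP^b\times(\PP^1)^J$ in it. Its degree is $n_b\binom k2^J$.

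Choose radii $\rho_r\le1$ such that the discs $|z-w_r|<\rho_r$ lift isomorphically at $p_r$ and $p'_r$ to $2J$ disjoint discs. For $|v_r|<\rho_r^2$, replace the $r$th pair of discs by the annulus $y^2=(z-w_r)^2-v_r$. This gives covers of genus $g+J$ with branch form $F\cdot\prod_r((z-w_r)^2-v_r)$. A nonzero section $s\in H^0(X_{b+2J},NL)$ thus has a nonzero expansion $\sum s_{\mathbf m}v^{\mathbf m}$ over $\mathbf m\in\mathbb N^J$. By Cauchy's inequality,
$$|s_{\mathbf m}|\le C_s\,\|F\|^N\prod_r(1+|w_r|)^{2N}\rho_r^{-2m_r}.$$
So $s_{\mathbf m}$ is a rational section on $Z$ of the pull-back of $\OO(N,2N,\dots,2N)$.

At a general point of a divisor of $Z$, the radii can be kept bounded below except in two situations. In the first, $w_r$ meets a branch point whose transposition moves $p_r$ or $p_r'$, and then $F(w_r)^{2m_r}s_{\mathbf m}$ is regular. In the second, $w_r$ meets $w_{r'}$ and the two pairs share a sheet, and then $(w_r-w_{r'})^{2m_r+2m_{r'}}s_{\mathbf m}$ is regular. Each situation concerns only a fraction $(2k-3)/\binom k2\le4/k$ of the sheets of $Z$ over the divisor in question.

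Let $\mathbf m$ be the lexicographically first index with $s_{\mathbf m}\ne0$. The set of indices of nonzero coefficients is invariant under permutations, so $m_1\le\dots\le m_J$. Expand $s$ in the same way at $J+1$ nodes, starting from genus $g-1$. The first index is then $(\mathbf m,m_{J+1})$, where $m_{J+1}$ is the order of $s_{\mathbf m}$ along the preimage of the divisor $\Delta_0\subseteq X_b$ of irreducible nodal covers. By symmetry again, this order is at least $m_J$.

\vskip 3pt
\noindent\emph{Step 2: for large $k$, some $s$ has $m_J>MN$.} Suppose not. For each $N$ there are then asymptotically at most $(MN)^J/J!$ first indices. All first coefficients lie in $H^0(Z,ND)$, where $D$ is the pull-back of $\OO(1,2,\dots,2)$ plus the polar divisor of Step 1 with each $m_r$ replaced by $M$. The push-forward of $D$, divided by the degree of $Z$, has multidegree at most
$$\Bigl(1+\frac{8MJ}k,\ 2+\frac{8Mb+16MJ}k,\ \dots\Bigr)\le\Bigl(1+\frac{8tJ}b,\ 2+24t,\ \dots,\ 2+24t\Bigr).$$
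For a finite map $q$ of degree $d$ one has $\vol(D)\le d\cdot\vol(q_*D/d)$. This follows from the concavity of $\vol^{1/\dim}$, see \cite{LM}, applied to the conjugates of $D$ on the Galois closure. Filtering $H^0(X_{b+2J},NL)$ by first indices and letting $N\to\infty$, we obtain
$$\frac{n_{b+2J}}{(b+2J)!}\le\frac{M^J}{J!}\cdot n_b\binom k2^J\cdot\frac{e^{8tJ}(2+24t)^J}{b!}.$$
As $(b+2J)!/b!\le(3b)^{2J}$ and $J!\ge(b/et)^J$, this gives $n_{b+2J}/n_b\le(C_tk^3)^J$, with $C_t$ depending only on $t$.

On the other hand, we can append to a monodromy tuple any $2J$ transpositions of $\fS_a$ with trivial product, where $a=\lceil k^{9/10}\rceil$. By the Cauchy--Schwarz inequality there are at least $\binom a2^{2J}/a!$ such sequences. For large $k$ we have $a!\le e^k\le e^{tJ}$. Hence $n_{b+2J}/n_b\ge(k^{18/5}/9e^t)^J$. This is a contradiction once $k$ is large in terms of $t$.

\vskip 3pt
\noindent\emph{Step 3: descent.} Take $s$ with $m_J>MN$. Fix general values of the $w_r$, and multiply together the values of $s_{\mathbf m}$ for all $d=\binom k2^J$ choices of pairs. Clear the poles with $\prod_rF(w_r)^{8dm_r/k}$. The result is a nonzero section of some $N'L$ on $X_b$, vanishing to order at least $m'=dm_J$ along $\Delta_0$, with
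$$\frac{N'}{m'}\le\frac1M+\frac{8J}k\le\frac{17b}{tk}.$$

Sending three of the branch points to three fixed general points defines a morphism from the space of admissible covers with ordered branch points to $X_b$. The pull-back of our section is nonzero. The pull-back of $L$ is the sum of the $b-3$ corresponding pull-backs of a point of $\mm_{0,4}$. Averaged over all triples, it has coefficients
$$\frac{b-3}3\binom i2\binom{b-i}2\binom b4^{-1}\le2h_E .$$
For at least half of the triples, a given colliding pair avoids the triple. In type $\Delta_0$ the section then vanishes to order at least $2m'$, because $v$ is a constant times the square of the difference of the two branch points. So $2N'h-m'\ell_{\Delta_0}$ is effective.
\end{proof}

\section{The bigness of the canonical class}

We now check the inequalities of Proposition \ref{criterion}, first for large $b/k^2$ and then for bounded $b/k^2$.

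\begin{proposition}\label{large}
There is an absolute constant $C_1\ge1$ such that $\hh_{g,k}$ is of general type for $k\ge7$ and $b\ge C_1k^2$.
\end{proposition}

\begin{proof}
Take $\mathfrak D=\bigl(\frac12+\frac1{20k}\bigr)\mathfrak B$. Up to errors $O(1/b)$ with absolute constants, the numbers $\gamma_E$ in types $\Delta$, $T$, $D$ are at least
$$2+\frac1{10k},\qquad\frac23+\frac8{81k}-\frac1{30k},\qquad1+\frac1{6k^2}.$$
For $i\ge5$ and $b$ large we have $\psi_E\ge4.9$ and $\gamma_E\ge0.48\,\psi_E-1>1$.
\end{proof}

\begin{proposition}\label{middle}
There is $k_0$ such that $\hh_{g,k}$ is of general type whenever $k\ge k_0$, $g\ge2k-1$ and $b\le C_1k^2$.
\end{proposition}

\begin{proof}
In this range $x=b/k\ge6-4/k$. By Proposition \ref{slope}, the class
$$\mathfrak Q=24\lambda-4\Bigl(1-\frac{C_2}k\Bigr)\delta^*$$
is pseudo-effective for an absolute constant $C_2$. We shall choose a small number $\xi>0$, then a large integer $t$, and then $k_0$. All implied constants are absolute, and we always assume $1/k\le\xi^2$. Set
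$$c=\frac{1+\xi}{(x-2)^2},\qquad a=c(x-1),\qquad\rho=\frac{\xi^2b}{C_1k^2}\le\xi^2,$$
and define $\alpha$, $\beta'$, $\beta$ by
$$2\alpha=\frac12+a+\frac2k-\rho,\qquad\alpha+\beta'=\frac12+\frac c2-\frac2k,\qquad\beta=\frac{k-1}{k-3}\beta' .$$
Then
\begin{equation}\label{weights}
a\le\frac5{16}+O(\xi),\qquad \beta=\frac14-\frac{a-c}2+O(\xi)\ge\frac18-O(\xi).
\end{equation}
In particular all weights in
$$\mathfrak D:=\alpha\,\mathfrak Q+\beta\,\mathfrak W+c\,\mathfrak X+\rho\,\mathfrak N_t$$
are positive, so $\mathfrak D$ is pseudo-effective for $k\ge k(t)$. The weights satisfy the identity $1-3\alpha-\beta'+c(x-\frac12)=\rho$. With (\ref{taut}) and Proposition \ref{hodge} it gives
\begin{equation}\label{gamma}
\gamma_E=\rho(\psi_E-h_E)-1+\sum_jf_j+\beta c_E,
\end{equation}
with an extra term $\xi^2t/(34C_1k)$ in type $\Delta_0$. Here
$$f_j=2\alpha\Bigl(m_j-\frac1{m_j}\Bigr)+4\alpha\Bigl(1-\frac{C_2}k\Bigr)\frac{\varepsilon_j}{m_j}-c\,\frac{u_j(m_jx-u_j)}{m_j}.$$

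We begin by estimating these terms, dropping the index $j$. If $\varepsilon\ge1$, we use $u(mx-u)\le m^2x^2/4$ and $cx^2/4=\frac{1+\xi}4+a$ to obtain
\begin{equation}\label{nontail}
f\ge\frac m4+\frac{2\varepsilon-1}m\Bigl(\frac12+a\Bigr)-O(\xi m).
\end{equation}
So $f\ge\frac34-O(\xi)$ if $\varepsilon=1$, and $f>2$ if $\varepsilon=5$.

If $\varepsilon=0$, the node cuts off a subcurve of genus zero. Since $f$ is unchanged under $u\mapsto mx-u$, we may assume that the branch of this subcurve at the node lies over $R_1$. The subcurve has some degree $d\ge0$ over $R_2$ and degree $d+m$ over $R_1$. By the Riemann--Hurwitz formula it contains $2d+m-1$ simple ramification points. Adding (\ref{kirch}) over its components gives
\begin{equation}\label{utail}
u=m-1-d(x-2).
\end{equation}
For $d=0$ we have $cu(mx-u)/m\le a(m-\frac1m)$, hence
\begin{equation}\label{tail}
f\ge\Bigl(\frac12-O(\xi)\Bigr)\Bigl(m-\frac1m\Bigr).
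\end{equation}
For $d\ge1$ the value of $f$ is larger by at least $c(x-2)(x-2+\frac xm)\ge(1+\xi)(1+\frac1m)$, so that $f>2$.

Call a node \emph{trivial} if it lies on a component of degree one. This is the case $\varepsilon=0$, $d=0$, $m=1$. We have shown that $f=0$ at trivial nodes and $f\ge\frac34-O(\xi)$ at all others.

\vskip 3pt
We now go through the boundary divisors. For $i=2$ the first term of (\ref{gamma}) is $2\rho-\rho_1$, where $\rho_1=\frac{4\rho}{b-1}\le5\xi^2/k^2$.

\vskip 3pt
\noindent{\bf (i)} In type $D$ there are two non-trivial nodes, each with $m=2$ and $u=1$. Thus
$$\gamma_E\ge1+\frac{4\beta}{(k-1)(k-2)}-\rho_1>1 .$$

\noindent{\bf (ii)} In type $T$ there is one non-trivial node, with $m=3$ and $u=2$. By (\ref{cE}) we have $\beta c_E\ge\frac43\beta'\frac{k-4}{k-2}$. Since $\beta'\le\frac14+\xi^2$,
$$\gamma_E\ge\frac23+\frac4{3k}-\frac{8\beta'}{3(k-2)}-\rho_1>\frac23 .$$

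\noindent{\bf (iii)} In type $\Delta$, the component of degree two over $R_1$ contains two nodes. They have $m=1$, a common value of $\varepsilon$, and $u_1+u_2=2$. Since $\beta c_E\ge4\beta'$, the right side of (\ref{gamma}) is at least
$$2-8\alpha+8\alpha\varepsilon+c(u_1^2+u_2^2)-O(1/k).$$
If $\varepsilon=5$, this exceeds $2$. If $\varepsilon=1$, we are in type $\Delta_0$, and the extra term $\xi^2t/(34C_1k)$ gives $\gamma_E>2$ once $t$ is large. This fixes the choice of $t$. If $\varepsilon=0$, then (\ref{utail}) with the sides exchanged gives $u_1\ge x$, say. Then $u_1^2+u_2^2\ge x^2+(x-2)^2$, and
$$\gamma_E\ge2c(x-2)^2-O(1/k)=2+2\xi-O(1/k)>2 .$$

For $i\ge5$ it suffices by (\ref{gamma}) to prove $\sum f_j+\beta c_E>2$. This is clear if there are three or more non-trivial nodes. Otherwise, delete the components of degree one from the dual graph. What remains is connected and has one or two edges, which leaves two cases.

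\vskip 3pt
\noindent{\bf (iv)} The remaining graph is a tree. Its nodes are separating, so we are done unless each has $\varepsilon=0$ and $d=0$. Each then cuts off a single rational component with $m_j-1$ simple ramification points. These components are all the ramified ones over one of the two sides. Hence $\sum(m_j-1)\ge5$, and (\ref{tail}) gives $\sum f_j\ge\frac52-O(\xi)$.

\vskip 3pt
\noindent{\bf (v)} The remaining graph consists of two components $A_1,A_2$, over $R_1,R_2$, meeting in two nodes. Put $s=m_1+m_2$. If $s\ge9$, then (\ref{nontail}) suffices, so let $s\le8$. By (\ref{weights}) and (\ref{nontail}), for $j=1,2$,
$$f_j+\beta\ge\frac{m_j}4+\frac1{2m_j}+\frac14+a\Bigl(\frac1{m_j}-\frac12\Bigr)-O(\xi)\ge1-O(\xi).$$
Since $\beta\ge\frac18-O(\xi)$, it is enough to show that $c_E\ge\frac94$.

We have $d_{A_1}+d_{A_2}=k+s$. For either component $A$ we have $d_A\ge s$, and $i_A\ge2d_A-s$ by the Riemann--Hurwitz formula. We apply (\ref{cE}), ignoring terms which tend to zero as $k\to\infty$. If some $d_A\le24$, then $c_E\ge\frac{16}7$. If some $d_A$ lies between $24$ and $\frac3{10}k$, then $c_E\ge2(\frac53)^2(\frac7{10})^2$. Otherwise $d_{A_2}\le\frac7{10}k+8$ and $i_{A_2}\ge\frac b2\ge3k-2$, so that $c_E\ge2(\frac97)^2$. All three bounds exceed $\frac94$.

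Proposition \ref{criterion} now applies to $\mathfrak D$.
\end{proof}

\vskip 3pt
\noindent\emph{Proof of Theorem \ref{main}.}
Take $g_0\ge\max(25,C_1k_0^2)$, and let $g\ge g_0$. Suppose first that $7\le k\le\frac{g+1}2$. If $b\ge C_1k^2$, we use Proposition \ref{large}. If not, then $k\ge k_0$, and we use Proposition \ref{middle}.

The range $\frac{g+2}2\le k\le g$ is known \cite{F}, and we recall the reason. The map $\sigma$ is dominant, and its fibre over a very general curve $C$ is birational to $W^1_k(C)$. This is a proper subvariety of a simple abelian variety, so its components are of general type \cite{U}. Since $\mm_g$ is of general type \cite{HM}, \cite{EH}, we conclude by the additivity of the Kodaira dimension over a base of general type \cite{V}. \hfill$\Box$

\vskip 5pt
\noindent\emph{Proof of Theorem \ref{class}.}
The locus $\mm^1_{g,k}$ is birational to $\hh_{g,k}$ for $k\le\frac{g+1}2$ and equals $\mm_g$ for larger $k$. This gives (i). In (ii), the case $g\ge k$ is Theorem \ref{main}, and the other two cases were recalled in the introduction. \hfill$\Box$

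\end{document}
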